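\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\oX}{\overline{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ru}{\mathrm{u}}
\newcommand{\rs}{\mathrm{s}}

\begin{document}
\title{Spectral determination of typical negatively curved surfaces and of their magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We multiply a negatively curved metric on a closed orientable surface by a random smooth conformal factor. Almost surely, the resulting surface is determined up to isometry by the set of lengths of its closed geodesics, among all closed orientable surfaces with Anosov geodesic flow. The lengths carry no marking and no multiplicities, and the two metrics are not assumed to be close. Consequently, almost every negatively curved surface is determined in this class by the eigenvalues of its Laplacian. This is the analogue, in variable curvature, of Wolpert's theorem on hyperbolic surfaces.

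We also consider magnetic Laplacians. On a typical surface with cusps, we show that the spectrum determines every trapping vector potential with compactly supported magnetic field, up to gauge and sign. For these metrics, this answers a question of Gol\'enia and Moroianu.
\end{abstract}

\section{Introduction}

Let $X$ be a connected orientable surface, obtained from a closed surface $\oX$ by removing a finite, possibly empty, set of points. We endow $X$ with a complete metric $g$ of negative curvature, which near each puncture is a hyperbolic cusp $y^{-2}(dy^2+d\theta^2)$. A smooth real $1$-form $A$ defines the magnetic Laplacian $\Delta_A:=(d+iA)^*(d+iA)$. When there are cusps, we always assume that $B:=dA$ has compact support and that $A$ is \emph{trapping}, i.e., that its integral around each cusp is not in $2\pi\Z$.

Gol\'enia and Moroianu \cite[Theorems 4.1 and 4.2]{GM} proved that $\Delta_A$ then has discrete spectrum, with a Weyl law whose leading term depends only on the area. They asked whether the full sequence of eigenvalues determines $B$. For $X$ closed and $A=0$, the corresponding question about $g$ is the classical inverse spectral problem.

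The spectrum does not always determine $g$. Vign\'eras \cite{V} found isospectral hyperbolic surfaces, and the construction of Sunada \cite{Su} gives examples in variable curvature as well. One expects such examples to be exceptional. Within the finite-dimensional family of hyperbolic metrics, this is a theorem of Wolpert \cite{W}; see \cite{BLS} for recent variations. In variable curvature, isospectral sets are compact \cite{OPS}, isospectral deformations are trivial \cite{GK}, and hyperbolic metrics are isolated in their isospectral class \cite{Sh}. We know of no earlier global uniqueness theorem for a dense set of negatively curved metrics.

The obstacle is the marking. The spectrum gives the lengths of the closed geodesics \cite{CdV,DG}. By Otal \cite{O} and Croke \cite{C}, these lengths determine $g$ once one knows which length belongs to which homotopy class. But the lengths become exponentially dense, and their gaps can be extremely small \cite{DJ}, so one cannot match them by proximity. We show that, for a typical metric, the marking can be read from the set of lengths itself.

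Let us say what typical means. Fix a metric $g_0$ as above. Let $(e_i)_{i\geq1}$ be an orthonormal basis of real Laplace eigenfunctions, ordered by eigenvalue, for some smooth metric on $\oX$. If $X$ is closed, set $\chi:=1$. Otherwise fix $\chi\in C_c^\infty(X)$ which vanishes only inside the hyperbolic cusps. Take numbers $\eps_i>0$ such that
\begin{equation}\label{e:eps}
\eps_i=O(i^{-k})\quad\text{and}\quad \log(1/\eps_i)=O(i^{1/k})\qquad\text{for every }k\geq 1,
\end{equation}
for instance $\eps_i=c\,e^{-(\log i)^2}$. Give $\Omega:=[-1,1]^{\mathbb N}$ the product of the uniform probability measures, and set
\begin{equation}\label{e:metric}
g_\omega:=\exp\Big(2\chi\sum_i\omega_i\eps_ie_i\Big)g_0,\qquad\omega\in\Omega.
\end{equation}
These metrics are smooth. We take $\sum\eps_i\|\chi e_i\|_{C^2}$ so small that their curvatures are bounded above by one negative constant.

\begin{definition}
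The \emph{length spectrum} $\cL(g)$ is the set of lengths of all closed geodesics, iterates included. For $\ell\in\cL(g)$ put
\begin{equation}\label{e:amp}
c_A(\ell):=\sum_\gamma\frac{\ell^\sharp_\gamma\,\cos\big(\int_\gamma A\big)}{|\det(1-P_\gamma)|^{1/2}},
\end{equation}
where $\gamma$ runs over the unoriented closed geodesics of length $\ell$, with primitive length $\ell_\gamma^\sharp$ and linear Poincar\'e map $P_\gamma$. We call $A$ \emph{non-cancelling} if $c_A(\ell)\neq0$ for all $\ell\in\cL(g)$. We write $A\sim A'$ if $A-A'$ is closed with periods in $2\pi\Z$.
\end{definition}

The potential $A=0$ is non-cancelling. By analyticity in the coupling constant $t$, so is $tA$ for every $A$ and all but countably many $t$. Isospectrality of operators is always meant with multiplicities.

\begin{theorem}\label{t:main}
Suppose that $X$ is closed. For almost every $\omega$ the following holds. Let $(X',g')$ be any closed connected orientable smooth surface with Anosov geodesic flow, for instance one of negative curvature.
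\begin{itemize}
\item[a)] If $\cL(g')=\cL(g_\omega)$, then $(X',g')$ is isometric to $(X,g_\omega)$.
\item[b)] If the Laplacians of $g'$ and $g_\omega$ are isospectral, then $(X',g')$ is isometric to $(X,g_\omega)$.
\item[c)] If $A$ on $(X,g_\omega)$ and $A'$ on $(X',g')$ are non-cancelling, and $\Delta_A$, $\Delta_{A'}$ are isospectral, then there is an isometry $F:X\to X'$ with $F^*A'\sim\pm A$.
\end{itemize}
\end{theorem}

The null set does not depend on the competitor $(X',g')$, on which no genericity is assumed. Since $g_0$ is arbitrary and the $\eps_i$ may be scaled down, the metrics satisfying a)--c) are $C^\infty$-dense among negatively curved metrics.

The statement a) is proved in Section \ref{s:closed}. Closed geodesics of $g'$ which shadow a homoclinic orbit have lengths forming an asymptotic arithmetic progression, with a complete expansion in powers of one multiplier. Such expansions have been used for marked spectra of billiards, see \cite{BDKL,DKL}. The new point is Theorem \ref{t:transfer}: almost surely, \emph{every} progression of this kind inside $\cL(g_\omega)$ comes from homoclinic orbits of $g_\omega$. Its proof is a Borel--Cantelli argument, in the spirit of the gap estimates of \cite{DJ,Sch}. It needs no lower bound on gaps, only a subexponential bound on clusters of lengths (Proposition \ref{p:cluster}). We then read the coordinates of the homoclinic orbits from the progressions, and rebuild the geodesic flow from these coordinates (Proposition \ref{p:cover}).

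The statements b) and c) are deduced in Section \ref{s:mag}, together with our second result. Here cusps are allowed and cancellations need not be excluded.

\begin{theorem}\label{t:mag}
For almost every $\omega$ the following holds. If two magnetic Laplacians $\Delta_A$ and $\Delta_{A'}$ on $(X,g_\omega)$ are isospectral, then $A'\sim\pm A$. In particular, the spectrum determines $B$ up to a global sign.
\end{theorem}

The sign cannot be removed, because complex conjugation intertwines $\Delta_A$ and $\Delta_{-A}$. On closed manifolds with simple length spectrum, results of this type go back to \cite{GK}; see \cite{CL,DF} for connections. We follow the same scheme. Note that on surfaces with cusps we treat the metric as known. We have not extended Theorem \ref{t:main} to them, because our proof of Proposition \ref{p:cluster} uses compactness.

The first appendix shows that a trapping cusp adds no singularity to the wave trace at positive times. The second one treats potentials with trivial holonomy along all closed geodesics.

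\section{Homoclinic geometry}\label{s:hom}

\subsection{Definitions}
In this section, all surfaces are closed and orientable, with Anosov geodesic flow. We denote by $\varphi_t$ the flow on $SX$ and by $\alpha$ the contact form. There are no conjugate points, and each nontrivial free homotopy class contains exactly one closed geodesic. We use freely the local product structure, bounded distortion along unstable leaves, and the density of the weak stable and unstable leaves, see \cite{KH}. For a smooth family of orbit segments of duration $\theta$, one has
\begin{equation}\label{e:first}
d\theta=\alpha|_{\text{final point}}-\alpha|_{\text{initial point}}.
\end{equation}

Let $a$ be a primitive closed geodesic of length $T$, and let $a_+,a_-$ be the periodic orbits given by its two orientations. Since $X$ is orientable, their multipliers are $q$ and $1/q$ with $0<q<1$. By Sternberg's normal form for smooth area-preserving maps \cite{St,BLW}, a section $\Sigma_+$ through a point of $a_+$ has smooth coordinates in which $d\alpha=dx\wedge dy$ and the return map is
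\begin{equation}\label{e:nf}
(x,y)\mapsto\big(x/\Lambda(xy),\,y\,\Lambda(xy)\big),\qquad\Lambda(0)=q.
\end{equation}
After sliding the section along the flow, we may assume that $\alpha=\frac12(x\,dy-y\,dx)$ on it. By \eqref{e:first}, the return time is then a function $\tau(I)$ of $I=xy$, with $\tau'=I\Lambda'/\Lambda$. Thus $\tau(I)=T+O(I^2)$. All this is preserved by the rescalings $(x,y)\mapsto(x/c,cy)$, $c\neq0$.

For $a_-$ we use the image $\Sigma_-$ of $\Sigma_+$ under $v\mapsto -v$, with the two coordinates exchanged. It has the same normal form.

For small $x,y$, set $\Psi^\ru_\pm(x,t):=\varphi_t(x,0)$ and $\Psi^\rs_\pm(y,t):=\varphi_t(0,y)$, starting from $\Sigma_\pm$. Extend these maps to $\R^2$ by
\begin{equation}\label{e:equiv}
\Psi^\ru_\pm(qx,t+T)=\Psi^\ru_\pm(x,t),\qquad\Psi^\rs_\pm(qy,t-T)=\Psi^\rs_\pm(y,t).
\end{equation}
They parametrize the weak unstable and stable leaves of $a_\pm$, with no identifications other than \eqref{e:equiv}. For fixed $t$ they parametrize strong leaves injectively. We omit the subscript $+$.

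\begin{definition}
Let $\sigma,\sigma'$ be signs. An \emph{excursion} from $a_\sigma$ to $a_{\sigma'}$ is a triple $u=(x_u,y_u,\ell_u)\in\R^3$ with $x_uy_u\neq0$ and
\[\Psi^\ru_\sigma(x_u,\ell_u)=\Psi^\rs_{\sigma'}(y_u,0).\]
We denote by $\cE\subset\R^3$ the set of excursions from $a_+$ to $a_+$.
\end{definition}

An excursion lies on a geodesic which spirals to $a$ at both ends; we call such geodesics \emph{homoclinic}. The other excursions on the same oriented geodesic are the \emph{shifts}
\[(q^jx_u,\;q^ky_u,\;\ell_u+(j+k)T),\qquad j,k\in\Z.\]
Reversing the orientation gives the excursion $(y_u,x_u,\ell_u)$ from $a_{-\sigma'}$ to $a_{-\sigma}$.

Suppose that $(0,y_u)$ lies in the chart. For $x$ near $x_u$, the orbit of $\Psi_\sigma^\ru(x,0)$ crosses $\Sigma_{\sigma'}$ at a time near $\ell_u$. Let $J_u$ be the derivative at $x=x_u$ of the first coordinate of the crossing point. By transversality of the stable and unstable leaves, $J_u\neq0$.

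\subsection{Chains of excursions}

\begin{lemma}\label{l:chain}
\begin{enumerate}
\item Let $u_1,\dots,u_j$ be excursions such that $u_i$ ends on the orbit where $u_{i+1}$ starts, indices being taken modulo $j$. For all large $m_1,\dots,m_j$, there is a closed geodesic $[u_1,m_1,\dots,u_j,m_j]$ which follows $u_1$, makes $m_1$ turns near $a$, follows $u_2$, and so on. Its length is
\[\sum_i(\ell_{u_i}+m_iT)+\Phi(t,t'),\qquad t_i:=q^{m_i},\quad t'_i:=m_iq^{m_i},\]
where $\Phi$ is smooth near $0\in\R^{2j}$ and
\[\Phi(t,t')=-\sum_iy_{u_i}x_{u_{i+1}}t_i+O(|t|^2+|t'|^2).\]
\item Let $u\in\cE$, with $(x_u,0)$ and $(0,y_u)$ in the chart. For large $m$ there is $w_m\in\cE$ of the form
\[w_m=\big(x_u+x_uq^m/J_u+o(q^m),\;y_u+o(1),\;2\ell_u+mT+o(1)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is invariant under shifts, so we may assume that all endpoints lie in the charts. Since $J_{u_i}\neq0$, the orbit segments near $u_i$ are parametrized by their initial $y$-coordinate $\eta_i$ and their final $x$-coordinate $\xi_i$. Such a segment runs from $(X_i,\eta_i)$ to $(\xi_i,Y_i)$ in time $\theta_i$, where $X_i,Y_i,\theta_i$ are smooth functions of $(\xi_i,\eta_i)$. By \eqref{e:first},
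\begin{equation}\label{e:theta}
\theta_i=\ell_{u_i}-\tfrac12(y_{u_i}\xi_i+x_{u_i}\eta_i)+O(\xi_i^2+\eta_i^2).
\end{equation}
Two consecutive segments are joined by $m_i$ returns if
\[\xi_i=\Lambda(I_i)^{m_i}X_{i+1},\qquad\eta_{i+1}=\Lambda(I_i)^{m_i}Y_i,\qquad I_i:=\xi_iY_i.\]
Write $\Lambda(I)=qe^{I\beta(I)}$, $\xi_i=t_i\hat\xi_i$ and $\eta_{i+1}=t_i\hat\eta_{i+1}$. The equations become
\[\hat\xi_i=E_iX_{i+1},\qquad\hat\eta_{i+1}=E_iY_i,\qquad E_i:=\exp\big(t_i'\hat\xi_iY_i\,\beta(t_i\hat\xi_iY_i)\big).\]
Regard $t$ and $t'$ as independent variables. At $t=t'=0$ the system reads $\hat\xi_i=x_{u_{i+1}}$, $\hat\eta_{i+1}=y_{u_i}$. The implicit function theorem gives a solution which is smooth in $(t,t')$. The $m_i$ returns take the time $m_i\tau(I_i)$, which equals $m_iT$ plus $t_it_i'$ times a smooth function. Adding \eqref{e:theta} proves the first point.

For the second one, take $u_1=u_2=u$, keep a single junction, and impose $\eta_1=\xi_2=0$. Then $\xi_1=x_uq^m(1+o(1))$ and $X_1=x_u+\xi_1/J_u+O(\xi_1^2)$.
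\end{proof}

\subsection{The excursions determine the flow}
Primes refer to a second surface with a primitive closed geodesic $a'$.

\begin{proposition}\label{p:cover}
Assume that $T'=T$, $q'=q$ and $\cE'\subset\cE$. Then there is a finite covering $F:SX'\to SX$ with $F\circ\varphi'_t=\varphi_t\circ F$.
\end{proposition}

\begin{proof}
Fix $y_0>0$ such that both charts contain $[-2y_0,2y_0]^2$. We proceed in three steps.

First, we show that $J'_u=J_u$ for $u\in\cE'$ with $|y_u|\leq y_0$. After a shift, we may assume $|x_u|\leq y_0$. Let $w_m\in\cE'$ be given by Lemma \ref{l:chain} for $g'$. It also belongs to $\cE$, and we follow it on $SX$. At time $\ell_u+o(1)$ it crosses $\Sigma_+$ at
\[\big(x_*q^m(1+o(1)),\;y_u+o(1)\big),\qquad x_*:=x_uJ_u/J'_u.\]
Fix $k$ with $q^k|x_*|<y_0$. After $m-k$ further returns, which take the time $(m-k)T+o(1)$, it is at $(q^kx_*,0)+o(1)$. At time $2\ell_u+mT+o(1)$ it must be at $(0,y_u)+o(1)$. In the limit,
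\[\Psi^\ru(x_*,\ell_u)=\Psi^\ru(q^kx_*,\ell_u+kT)=\Psi^\rs(y_u,0)=\Psi^\ru(x_u,\ell_u).\]
Hence $x_*=x_u$, as claimed.

Second, we compare $\varrho(x,t):=|\partial_x\Psi^\ru(x,t)|$ with $\varrho'(x,t)$. On each surface we have the following facts.
\begin{itemize}
\item[(i)] If $|y_u|\leq y_0$, then $\varrho(x_u,\ell_u)\asymp|J_u|$. Indeed, the strong unstable direction is uniformly transverse to the weak stable leaf along $\{0\}\times[-y_0,y_0]$.
\item[(ii)] If the arc $\Psi^\ru([x_1,x_2],t)$ has bounded length, then $\varrho(x_1,t)\asymp\varrho(x_2,t)$. This is bounded distortion along backward orbits, since $\varrho(x,t-kT)=q^k\varrho(q^kx,t)$ and $q^kx\to0$.
\item[(iii)] If $|x_2-x_1|\varrho(x_1,t)$ is bounded, then this arc has bounded length. To see it, flow back for a bounded time until this product is small, and use (ii).
\end{itemize}
By density and compactness, there is $C$ such that the set
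\[\{\Psi'^{\rs}(y,s): qy_0\leq|y|\leq y_0,\ |s|\leq C\}\]
meets every strong unstable arc of length one in $SX'$. Given $(x,t)$, apply this to the arc centred at $\Psi'^{\ru}(x,t)$. We obtain $u\in\cE'$ with $|y_u|\leq y_0$, $|\ell_u-t|\leq C$ and, by (i), (ii) and the first step,
\[\varrho'(x,t)\asymp\varrho'(x_u,t)\asymp|J_u|\asymp\varrho(x_u,t),\qquad|x-x_u|\,\varrho'(x_u,t)=O(1).\]
Now (iii) and (ii) on $X$ give $\varrho(x_u,t)\asymp\varrho(x,t)$. Thus $\varrho\asymp\varrho'$ on $\R^2$.

It follows that $F^\ru:\Psi'^{\ru}(x,t)\mapsto\Psi^\ru(x,t)$, which is well defined by \eqref{e:equiv}, is bi-Lipschitz for the intrinsic metrics of the weak unstable leaves. Reversing time, the same holds for $F^\rs:\Psi'^{\rs}(y,t)\mapsto\Psi^\rs(y,t)$.

Third, let $Z\subset SX'$ be the intersection of the weak stable and unstable leaves of $a'_+$. It is dense. The inclusion $\cE'\subset\cE$ says that $F^\ru=F^\rs$ on $Z$; call this map $F$. Let $z_1,z_2\in Z$ be close. The local weak unstable leaf of $z_1$ meets the local strong stable leaf of $z_2$ at a point $z_3$, which again lies in $Z$. By transversality, $d(z_1,z_2)$ is comparable to the sum of the two leaf distances to $z_3$. The same holds for the three images in $SX$. Therefore $d(Fz_1,Fz_2)\asymp d(z_1,z_2)$, uniformly at small scales. So $F$ extends to a continuous, locally injective map which intertwines the flows. By invariance of domain and compactness, it is a finite covering.
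\end{proof}

\section{The lengths of a random metric}\label{s:random}

We label unoriented closed geodesics by their free homotopy classes $\delta$. Let $\ell_\delta(\omega)$ be the length and $\mu_\delta$ the arclength measure on $X$ of the $g_\omega$-geodesic in the class $\delta$, counted with multiplicity. Put $|\delta|:=\ell_\delta(0)$, so that $\ell_\delta\asymp|\delta|$ uniformly. There are at most $e^{C_0L}$ classes with $|\delta|\leq L$, for some $C_0$. With $\partial_i:=\partial/\partial\omega_i$, one has
\begin{equation}\label{e:var}
\partial_i\ell_\delta=\eps_i\int\chi e_i\,d\mu_\delta,\qquad|\partial_i\ell_\delta|+|\partial_i^2\ell_\delta|\leq C|\delta|,
\end{equation}
with $C$ independent of $i,\delta,\omega$. The last bound follows from the second variation formula: the functions $\eps_i\chi e_i$ are bounded in $C^1$, and the Jacobi operator $-\partial_t^2-K$, where $K$ is the curvature, is bounded below by a positive constant.

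\subsection{Independence}

\begin{lemma}\label{l:indep}
For almost every $\omega$:
\begin{enumerate}
\item The lengths of the primitive closed geodesics are linearly independent over $\Q$.
\item Let $X$ be closed and let $a$ be a simple closed geodesic. Choose one excursion $u$ on each unoriented homoclinic geodesic. For a suitable choice of the chart $\Sigma_+$, the numbers $T$, $q$ and all the $x_u,y_u,\ell_u$ are algebraically independent over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $r$ of these quantities as functions of the conformal factor. Suppose that their differentials are independent at every point. Since the span of the $e_i$ is dense in $C^\infty(\oX)$, at each $\omega$ the Jacobian with respect to some $r$ variables $\omega_i$ is nonzero. By the inverse function theorem and Fubini's theorem, the zero set of a nonzero polynomial then has a null preimage. There are countably many rational polynomials, so it suffices to check independence of the differentials.

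In the first case, they are the measures $\chi\mu_\delta$. These are independent, since each closed geodesic meets $\{\chi\neq0\}$ and distinct ones cross at finitely many points.

In the second case, the homoclinic geodesics are labelled by the endpoints of lifts of $a$, so they persist for all $\omega$. The maps $\Psi^\ru,\Psi^\rs$ are determined by the origin of $\Sigma_+$ and by the vector $\partial_x$ there. We place the origin over a fixed curve transverse to $a$, and give $\partial_x$ unit length. Countably many such local choices cover $\Omega$. Our quantities are then $C^1$ functions of the metric, by the regular dependence of invariant manifolds and of their transverse intersections on parameters.

Vary the metric to $e^{2sh}g_\omega$. Both $dT$ and $dq$ vanish on functions $h$ supported away from $a$. They are independent: $dT(h)=\int_ah$, while a function equal to $\operatorname{dist}(\cdot,a)^2$ near $a$ fixes $T$, decreases the curvature along $a$, and has $dq(h)\neq0$ by the Riccati equation.

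Given finitely many homoclinic geodesics, choose on one of them, carrying $u$, a short arc which avoids $a$ and all the other strands. If $h$ is supported near this arc, only $x_u,y_u,\ell_u$ vary, and $d\ell_u(h)=\int h$ along the arc. Suppose also that $h=0$ on the arc. The normal displacement $\zeta$ of the geodesic solves $\zeta''+K\zeta=\partial_\nu h$ and decays at both ends. Let $Y_\rs,Y_\ru$ be the stable and unstable Jacobi fields. Variation of constants shows that $dx_u(h)$ and $dy_u(h)$ are fixed nonzero multiples of $\int Y_\rs\partial_\nu h$ and $\int Y_\ru\partial_\nu h$. Since $Y_\rs,Y_\ru$ are independent on the arc, the three variations can be prescribed freely. This gives the required independence.
\end{proof}

\subsection{Clusters of lengths}
From here to the end of Section \ref{s:closed}, $X$ is closed. We use two elementary estimates. If $f\in C^2([-1,1])$, $|f''|\leq M$ and $0<\eta\leq1\leq M$, then
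\begin{equation}\label{e:sub}
\operatorname{meas}\{|f|\leq t,\ |f'|\geq\eta\}\leq 20\,Mt/\eta^2.
\end{equation}
Indeed, cut $[-1,1]$ into at most $5M/\eta$ intervals of length at most $\eta/2M$. On those which meet the set, $|f'|\geq\eta/2$.

Next, let $\nu$ be a signed measure on $X$ with $|\eps_i\int e_i\,d\nu|\leq\eta$ for $i\leq I$. Then
\begin{equation}\label{e:test}
\Big|\int h\,d\nu\Big|\leq C\|h\|_{C^8}\Big(\eta\max_{i\leq I}\eps_i^{-1}+\|\nu\|\,I^{-2}\Big),
\end{equation}
because the coefficients of $h$ are $O(\|h\|_{C^8}i^{-4})$ and $\|e_i\|_\infty=O(i^{1/2})$.

\begin{proposition}\label{p:cluster}
There is $D>0$ such that the following holds for almost every $\omega$. For every $\epsilon>0$ and all large integers $L$, each interval of length $e^{-DL}$ contains $\ell_\delta(\omega)$ for at most $e^{\epsilon L}$ classes with $|\delta|\leq L$.
\end{proposition}

It is essential that $D$ does not depend on $\epsilon$.

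\begin{proof}
Take $D:=2C_0+4$. Let $|\delta|,|\tilde\delta|\leq L$ and $f:=\ell_\delta-\ell_{\tilde\delta}$. By \eqref{e:var} and \eqref{e:sub}, the event
\[|f|\leq e^{-DL},\qquad|\partial_if|\geq e^{-L}\]
has probability $O(Le^{(2-D)L})$. Sum over $\delta,\tilde\delta$, over $i\leq e^L$ and over $L$. By the Borel--Cantelli lemma, almost surely none of these events occurs for large $L$.

Fix such an $\omega$ and an integer $k\geq2$, and put $\rho:=L^{-k}$. Suppose that $|f(\omega)|\leq e^{-DL}$. We claim that, for large $L$, the geodesic $\tilde\delta$ lies in the $\rho$-neighbourhood of $\delta$. Otherwise there is a bump function $h$ with $\|h\|_{C^8}\leq C\rho^{-8}$ which vanishes on $\delta$ and has $\int h\,d\mu_{\tilde\delta}\geq c\rho$. Apply \eqref{e:test} to $\mu_\delta-\mu_{\tilde\delta}$ with $I=\rho^{-5}$. By \eqref{e:eps} we get $c\rho\leq C(\rho^{-8}e^{-L/2}+L\rho^2)$, which is false for large $L$.

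It remains to count the closed geodesics $\tilde\delta$ of length $O(L)$ in this neighbourhood. Fix $r$ small compared with the injectivity radius, and cut $\delta$ into $O(L)$ arcs of length at most $r$. An arc of $\tilde\delta$ of length $r$ is covered by their $\rho$-neighbourhoods. It therefore contains two points, at distance at least $c/L$ from each other, which are $\rho$-close to the same arc of $\delta$. Hence every unit tangent vector of $\tilde\delta$ lies within $CL\rho$ of a unit tangent vector of $\delta$, in one of its two orientations. The orbits of two such vectors stay $r$-close during a time $m=ck\log L$, where $c>0$ does not depend on $k$.

At each multiple of $m$ along $\tilde\delta$, record one of the $O(L)$ unit tangent vectors of $\delta$ at the cutting points, whose orbit stays $2r$-close to $\tilde\delta$ during the next time $m$. This record, with the length of $\tilde\delta$ up to an error $r$, determines the free homotopy class of $\tilde\delta$. There are thus at most $CL(CL)^{1+CL/m}\leq e^{C'L/k}$ possibilities for large $L$, with $C'$ independent of $k$. Take $k\geq C'/\epsilon$.
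\end{proof}

\section{Analysis of asymptotic progressions}\label{s:prog}

The next theorem is the heart of the paper. It turns a relation between lengths into a relation between the geodesics themselves.

\begin{theorem}\label{t:transfer}
For almost every $\omega$ the following holds. Let $b$ be a closed geodesic, not necessarily primitive. Let $0<p<1$, and let $\Phi$ be smooth near $0\in\R^2$. Suppose that some closed geodesics $\delta_n$ satisfy
\begin{equation}\label{e:prog}
\ell_{\delta_n}(\omega)=n\,\ell_b(\omega)+\Phi(p^n,np^n)\qquad\text{for all large }n.
\end{equation}
Then $\int h\,d(\mu_{\delta_n}-n\mu_b)$ converges for every $h\in C^\infty(X)$.
\end{theorem}

The null set must work for all $p$, $\Phi$ and $(\delta_n)$ at once. A direct union bound fails. Indeed, \eqref{e:prog} gives linear relations between the lengths, of any exponential accuracy, but the number of terms grows faster than the accuracy, and each term can be chosen in exponentially many ways. We show instead that the early terms of the sequence leave few choices for the later ones.

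\begin{proof}
It suffices to treat a fixed class $b$ and all $p\leq p_1$, for a fixed rational $p_1<1$. Fix an integer $\kappa$ such that \eqref{e:prog} implies $|\delta_n|\leq\kappa n$ for large $n$; it depends only on $b$. With $D$ from Proposition \ref{p:cluster}, choose integers
\[D_1\geq D\kappa+1,\qquad N:=2D_1+8,\qquad k_0\ \text{ with }\ p_1^{k_0}\leq e^{-N-1}.\]
Let $\mathsf S$ be the shift on sequences, $(\mathsf Sz)_m=z_{m+1}$. For $0\leq r\leq p_1$, set
\[Q_r:=\prod_{k=1}^{k_0}(\mathsf S-r^k)^{N+k_0+1},\qquad R_r:=(\mathsf S-1)Q_r.\]
Let $d$ be the degree of $R_r$, and put $\epsilon:=1/(2\kappa(d+1))$. The root $1$ is simple and the other roots lie in $[0,p_1]$. Hence the fundamental solution of the forward recurrence $R_rz=0$ is bounded, uniformly in $r$.

\smallskip\noindent\emph{The relations.}
Put $z_m:=\ell_{\delta_m}-m\ell_b$, viewed as a function on $\Omega$. If \eqref{e:prog} holds at $\omega$, Taylor's formula gives
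\[z_m(\omega)=\sum_{k=0}^{k_0}P_k(m)p^{km}+O(e^{-(N+1)m}),\qquad\deg P_k\leq k.\]
Let $G_n:=e^{-n}\Z\cap[0,p_1]$, and take $r_n\in G_n$ with $|r_n-p|\leq e^{-n}$. The factor $\mathsf S-1$ kills the term $k=0$. For $k\geq1$, the operator $(\mathsf S-p^k)^{k+1}$ kills $P_k(m)p^{km}$. By the binomial formula, $(\mathsf S-r_n^k)^{N+k_0+1}$ therefore maps this term to $O(|r_n-p|^{N+1})$. So for all large $n$,
\begin{equation}\label{e:rel}
|(R_{r_n}z)_m(\omega)|\leq e^{-Nn}\qquad\text{for all }m\geq n.
\end{equation}

Fix an integer $n_*$. Let $E\subset\Omega$ be the Borel set on which the bound of Proposition \ref{p:cluster} holds, with our $\epsilon$, for all $L\geq n_*$. Call a finite sequence $(\delta_m)_{n_*\leq m\leq n+d}$ \emph{admissible at $\omega$} if $|\delta_m|\leq\kappa m$ throughout, and if for every $k\in[n_*,n]$ there is $r_k\in G_k$ with
\[|(R_{r_k}z)_m(\omega)|\leq e^{-Nk}\qquad\text{for }k\leq m\leq n.\]
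Its \emph{state} is $(\delta_n,\dots,\delta_{n+d})$. For almost every $\omega$ and any sequence satisfying \eqref{e:prog}, there is $n_*$ such that $\omega\in E$ and all truncations are admissible. We may thus work with $n_*$ fixed. The constants below may depend on it.

\smallskip\noindent\emph{Counting the states.}
Let $I\subset\Omega$ be a segment parallel to a coordinate axis, of length at most $e^{-D_1n}$. Count the states, at index $n$, of all sequences which are admissible at some point of $I\cap E$. Let $s_n$ be the supremum of this number over all $I$. We claim that
\begin{equation}\label{e:states}
s_n\leq Ce^{3n}.
\end{equation}

Let $n$ be large, $n':=\lceil n/2\rceil$, and fix one point $\omega_I\in I\cap E$. Take a sequence admissible at $\omega\in I\cap E$. Its truncation is admissible too, so there are at most $s_{n'}$ choices for its state at index $n'$. There are $O(e^{n/2})$ choices for $r_{n'}$. By \eqref{e:var},
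\[(R_{r_{n'}}z)_m(\omega_I)=O(e^{-Nn/2}+ne^{-D_1n}),\qquad n'\leq m\leq n.\]
Solve this recurrence forward. Once the two choices above are made, each of the numbers $\ell_{\delta_m}(\omega_I)$, $n\leq m\leq n+d$, is confined to a known interval of length $O(n^2e^{-D_1n})$. For large $n$, this is less than $e^{-DL}$ with $L:=\kappa(n+d)$. Since $\omega_I\in E$, at most $e^{\epsilon L}$ choices remain for each of these $d+1$ classes, hence $O(e^{n/2})$ for the state. Therefore
\[s_n\leq Ce^ns_{\lceil n/2\rceil}\]
for all large $n$. Each $s_n$ is finite, so \eqref{e:states} follows by induction.

\smallskip\noindent\emph{Differentiating the relations.}
Let $B_{n,i}$ be the set of $\omega\in E$ for which some admissible sequence, with state at index $n$, and some $r\in G_n$ satisfy
\[|(R_rz)_n(\omega)|\leq e^{-Nn},\qquad|\partial_i(R_rz)_n(\omega)|\geq e^{-n}.\]
This set is Borel, as only finitely many sequences are involved. The function $(R_rz)_n$ depends only on $r$ and on the state, and its second derivative in $\omega_i$ is $O(n)$. Cover a line in the direction $i$ by $O(e^{D_1n})$ segments $I$. On each of them use \eqref{e:states}, the bound $\#G_n=O(e^n)$, and \eqref{e:sub}. Fubini's theorem gives
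\[\mathbb P(B_{n,i})\leq C\,e^{D_1n}\cdot e^{3n}\cdot e^{n}\cdot n\,e^{(2-N)n}\leq Cne^{-2n}.\]
This is summable over $n$ and $i\leq n^2$. So, outside a null set, every sequence satisfying \eqref{e:prog} obeys
\[|\partial_i(R_{r_n}z)_n(\omega)|\leq e^{-n}\qquad\text{for $n$ large and }i\leq n^2.\]

Put $\nu_n:=\mu_{\delta_n}-n\mu_b$, a measure of total variation $O(n)$. By \eqref{e:var}, \eqref{e:test} and \eqref{e:eps}, we have $\int h\,d(R_{r_n}\nu)_n=O(n^{-3})$. Replacing $r_n$ by $p$ costs $O(ne^{-n})$. Hence $w_n:=\int h\,d(\nu_{n+1}-\nu_n)$ satisfies $(Q_pw)_n=O(n^{-3})$. All roots of $Q_p$ lie in $(0,1)$, so $w_n=O(n^{-3})$. This is summable, and the theorem follows.
\end{proof}

\section{Rigidity in the closed case}\label{s:closed}

We prove Theorem \ref{t:main} a). Fix $\omega$ satisfying Lemma \ref{l:indep} and Theorem \ref{t:transfer}. Write $g:=g_\omega$ and assume that $\cL(g')=\cL(g)$. Let $a$ and $a'$ be shortest closed geodesics of $g$ and $g'$. They are primitive, they have the same length $T$, and $a$ is simple. We use for $a$ the chart given by Lemma \ref{l:indep}.

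\subsection{Recognizing chains}

\begin{lemma}\label{l:recog}
Let $\delta_n$ satisfy \eqref{e:prog} with $b=a$ or $b=a^2$, and suppose that $\ell_{\delta_n}\notin T\Z$ for large $n$. Then every subsequence has a further subsequence along which
\[\delta_n=[u_1,m_1(n),\dots,u_j,m_j(n)],\]
with $j\geq1$ fixed excursions and all $m_i(n)\to\infty$.
\end{lemma}

\begin{proof}
Let $U'\Subset U$ be two annular collars of $a$. Apply Theorem \ref{t:transfer} to a function $h\geq0$ which vanishes on $a$ and equals $1$ outside $U'$. We find that $\delta_n$ spends a bounded time outside $U'$. It is not contained in $U$, since it is not an iterate of $a$. So it consists of a bounded number of arcs inside $U$, joined by arcs of bounded length.

Regard $a$ as an element of $\pi_1(X)$. Along a subsequence, $\delta_n$ is then the class of $\gamma_1a^{k_1}\cdots\gamma_ja^{k_j}$ with fixed $\gamma_i$. Extract further, absorb the exponents which remain bounded, and merge neighbouring powers whenever $\gamma_i\in\langle a\rangle$. After finitely many such steps, $\gamma_i\notin\langle a\rangle$ and each $k_i$ tends to $+\infty$ or $-\infty$.

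In the universal cover, join the repelling point of $a^{k_{i-1}}$ to the image under $\gamma_i$ of the attracting point of $a^{k_i}$. This geodesic projects to a homoclinic one; let $u_i$ be an excursion on it. The closed geodesic of Lemma \ref{l:chain}, with $m_i=|k_i|$ up to additive constants, is freely homotopic to $\delta_n$. Hence it is $\delta_n$.
\end{proof}

\subsection{Recovering the excursions}

\begin{lemma}\label{l:one}
One has $q'=q$. For every $u'\in\cE'$ there is $u\in\cE$ with $\ell_u=\ell_{u'}$ and $x_uy_u=x_{u'}y_{u'}$.
\end{lemma}

\begin{proof}
Choose closed geodesics $\delta_n$ of $g$ with the same lengths as $[u',n]$. By Lemma \ref{l:chain}, they satisfy \eqref{e:prog}, and
\begin{equation}\label{e:one}
\ell_{\delta_n}-nT-\ell_{u'}=-x_{u'}y_{u'}\,q'^{\,n}(1+o(1)).
\end{equation}
In particular $\ell_{\delta_n}\notin T\Z$ for large $n$, so Lemma \ref{l:recog} applies.

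Suppose that some subsequence has $j=1$. Reversing $\delta_n$ if necessary, it has the form $[u,m(n)]$ with $u\in\cE$. By \eqref{e:one}, $m(n)-n$ is eventually constant, and after a shift of $u$ we have $m(n)=n$ and $\ell_u=\ell_{u'}$. Then $x_uy_uq^n/(x_{u'}y_{u'}q'^{\,n})\to1$, which proves the lemma.

Assume now that $j\geq2$ for every subsequence given by Lemma \ref{l:recog}. Write $q'=q^\lambda$, with $\lambda>0$. Along such a subsequence, $\sum m_i-n$ is eventually constant, so $m:=\min m_i\leq n/2+O(1)$. We may arrange that each $m_i-m$ is constant or tends to infinity. By Lemma \ref{l:chain}, the left-hand side of \eqref{e:one} is $-(P+o(1))q^m$, where $P$ is a nonempty sum of terms $y_{u_i}x_{u_{i+1}}q^{k}$ with $k\in\Z$. In the independent variables of Lemma \ref{l:indep}, $P$ is a polynomial with positive integer coefficients, Laurent in $q$. So $P\neq0$, and
\begin{equation}\label{e:lim}
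x_{u'}y_{u'}\,q^{\lambda n-m}\longrightarrow P.
\end{equation}
This forces $\lambda\leq1/2$.

Only countably many numbers $P$ can occur. By \eqref{e:lim}, the sequence $\lambda n$ modulo $1$ has only countably many accumulation points, so $\lambda$ is rational. Let $c$ be its denominator. Use \eqref{e:lim} along $n\equiv0$ and along $n\equiv1$ modulo $c$. We obtain two polynomials as above with $P_1=q^{\lambda+k}P_0$ for some $k\in\Z$. By algebraic independence, $P_1^c=q^{c\lambda+ck}P_0^c$ is an identity of polynomials. Comparing the orders at $q=0$ gives $\lambda\in\Z$. This contradicts $0<\lambda\leq1/2$.
\end{proof}

\begin{lemma}\label{l:two}
After rescaling the chart of $a'$, and possibly exchanging $a_+$ with $a_-$, one has $\cE'\subset\cE$.
\end{lemma}

\begin{proof}
For each $u'\in\cE'$ fix $u\in\cE$ as in Lemma \ref{l:one}. Given $u',v'$, choose $\delta_n$ with the length of $[u',n,v',n]$:
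\begin{equation}\label{e:two}
\ell_{\delta_n}=2nT+\ell_u+\ell_v-(y_{u'}x_{v'}+y_{v'}x_{u'})q^n+o(q^n).
\end{equation}
This is a progression \eqref{e:prog} with $b=a^2$, and $\ell_u+\ell_v\notin T\Z$ by Lemma \ref{l:indep}. Take a subsequence as in Lemma \ref{l:recog}. Then $\sum\ell_{u_i}\equiv\ell_u+\ell_v$ modulo $T$. By Lemma \ref{l:indep}, $j=2$, and $u_1,u_2$ are shifts of $u,v$ or of their reverses. Consecutive excursions must fit together, so either both are reversed or neither is.

We may therefore write $\delta_n=[u,n+k_n,v,n-k_n]$. If $k_n$ were unbounded, the correction term in Lemma \ref{l:chain} would not be $O(q^n)$, contrary to \eqref{e:two}. So for some $k\in\Z$,
\[y_{u'}x_{v'}+y_{v'}x_{u'}=q^ky_ux_v+q^{-k}y_vx_u.\]
By Lemma \ref{l:one}, the two terms on the left have the same product as the two on the right. Hence
\begin{equation}\label{e:alt}
y_{u'}x_{v'}=q^ky_ux_v\qquad\text{or}\qquad y_{u'}x_{v'}=q^{-k}y_vx_u.
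\end{equation}

Define two maps $\cE'\to\R^*/q^{\Z}$ by $f_1(u'):=x_{u'}/x_u$ and $f_2(u'):=x_{u'}/y_u$. Since $y_{u'}=x_uy_u/x_{u'}$, the alternative \eqref{e:alt} says that every pair $u',v'$ has the same image under $f_1$ or under $f_2$. Then one of the two maps is constant. Indeed, if $f_1(u')\neq f_1(v')$, then $f_2(u')=f_2(v')$, and any $w'$ differs under $f_1$ from $u'$ or from $v'$, so that $f_2(w')=f_2(u')$.

If $f_1$ is the class of $c$, then each $(x_{u'}/c,\,cy_{u'},\,\ell_{u'})$ is a shift of $u$ and lies in $\cE$. If $f_2$ is the class of $c$, this triple is a shift of $(y_u,x_u,\ell_u)$, which is an excursion from $a_-$ to $a_-$.
\end{proof}

\subsection{From the flow to the metric}
We use marked length spectrum rigidity in the form of Croke, Fathi and Feldman \cite{CFF}, which extends \cite{O,C}: on a closed surface of genus at least two, a metric without conjugate points and a metric of nonpositive curvature are isometric if their closed geodesics have the same length in each free homotopy class.

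By Lemmata \ref{l:one} and \ref{l:two} and Proposition \ref{p:cover}, there is a finite covering $F:SX'\to SX$ which intertwines the flows. Put $\Gamma:=\pi_1(X)$ and $\Gamma':=\pi_1(X')$. The class of the fibre is central in $\pi_1(SX')$, and finite-index subgroups of $\Gamma$ have trivial centralizer. So $F_*$ sends this class to a nonzero power of the fibre of $SX$, and descends to a homomorphism $\rho:\Gamma'\to\Gamma$. Its image has finite index. Its kernel is finite, hence trivial. Since $F$ maps closed orbits to closed orbits and preserves time, $\rho$ preserves the lengths of closed geodesics.

Let $\widehat X$ be the Riemannian cover of $X$ with group $\rho(\Gamma')$. The isomorphism $\Gamma'\to\rho(\Gamma')$ is induced by a diffeomorphism $X'\to\widehat X$, so $X'$ is isometric to $\widehat X$ by the theorem just quoted.

Finally, $\widehat X$ and $X$ have the same length spectrum. By Lemma \ref{l:indep}, each primitive element of $\Gamma$ is then conjugate into $\rho(\Gamma')$, and hence so is every element. A group is never the union of the conjugates of a proper subgroup of finite index. Thus $\widehat X=X$, and Theorem \ref{t:main} a) is proved. \qed

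\section{Application to magnetic Laplacians}\label{s:mag}

We recall the trace formula of Duistermaat and Guillemin \cite{DG}, for a closed surface with Anosov geodesic flow. The distribution
\[\mathcal W(t):=\operatorname{Tr}\cos\big(t\sqrt{\Delta_A-1/4}\big),\qquad t>0,\]
is smooth outside $\cL(g)$. Its leading singularity at $\ell\in\cL(g)$ is a universal nonzero multiple of $c_A(\ell)\,\mathrm{p.v.}(t-\ell)^{-1}$. There is no Maslov factor, because there are no conjugate points. The holonomy in \eqref{e:amp} comes from the subprincipal symbol, and the shift by $1/4$ does not affect this leading term. By Appendix \ref{a:trace}, the same statement holds on our surfaces with cusps.

\begin{proof}[Proof of Theorem \ref{t:mag}]
Take $\omega$ as in Lemma \ref{l:indep}. Each sum \eqref{e:amp} then has one term, so the trace formula gives $\cos\int_\gamma A=\cos\int_\gamma A'$ for every closed geodesic $\gamma$. Put $b_\pm:=A\pm A'$. For each $\gamma$, one of the two numbers $\int_\gamma b_\pm$ lies in $2\pi\Z$.

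We claim that one sign works for all $\gamma$. Otherwise there are oriented closed geodesics $\gamma_\pm$ with $\theta_\pm:=\int_{\gamma_\pm}b_\pm\notin2\pi\Z$, and then $\int_{\gamma_\pm}b_\mp\in2\pi\Z$. They are not iterates of the same primitive geodesic. Represent them by elements of $\pi_1(X)$. As $n,m\to\infty$, the closed geodesic in the class $\gamma_+^n\gamma_-^m$ shadows, exponentially well, two fixed geodesics which connect $\gamma_+$ and $\gamma_-$. Modulo $2\pi$, the integrals of $b_+$ and $b_-$ along it are therefore
\[n\theta_++c_++o(1)\qquad\text{and}\qquad m\theta_-+c_-+o(1),\]
with constants $c_\pm$. For one of any two consecutive large values of $n$, the first number stays a fixed distance away from $2\pi\Z$. The same holds for $m$ and the second number. This is a contradiction.

The theorem now follows from Lemma \ref{l:hol}, applied to $b_+$ or $b_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} b) and c)]
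For a non-cancelling potential, the singular support of $\mathcal W$ in $(0,\infty)$ is exactly the length spectrum. Under the hypotheses of c), we thus have $\cL(g')=\cL(g_\omega)$, and a) provides an isometry $F:X\to X'$. Theorem \ref{t:mag}, applied to $A$ and $F^*A'$, completes the proof of c). The point b) is the case $A=A'=0$.
\end{proof}

\appendix

\section{The wave trace in a trapping cusp}\label{a:trace}

Let $X$ have cusps. The trace $\mathcal W$ is a distribution by the Weyl law of \cite{GM}. Fix $t_0$ and test it against $f\in C_c^\infty((0,t_0))$. Choose $\psi\in C_c^\infty(X)$ which depends only on the height $y$ in the cusps. We take it equal to $1$ on a compact set containing the closed geodesics of length at most $t_0$, and the $t_0$-neighbourhood of the region where the metric is not a hyperbolic cusp or $B\neq0$.

By finite propagation speed, the trace localized by $\psi$ can be computed on a closed surface containing a large compact part of $X$. It has the singularities described in Section \ref{s:mag}. We check that the trace localized by $1-\psi$ is smooth, following Selberg's computation of the parabolic term \cite[Chapter 10]{I}.

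Normalize a cusp to have width one, and let $2\pi\beta\notin2\pi\Z$ be the flux around it. Its contribution is
\[\int\big(1-\psi(y)\big)\sum_{k\in\Z}e^{2\pi ik\beta}\,\kappa(k^2/y^2)\,\frac{dy}{y^2}.\]
Here $\kappa$ is the point-pair invariant attached to $f$. Up to a constant factor,
\[\kappa(v)=\int_v^\infty(s-v)^{-1/2}\phi'(s)\,ds,\qquad\phi\big(4\sinh^2(t/2)\big)=f(t).\]
The term $k=0$ is a multiple of $\kappa(0)$, which is the integral of $f$ against a function smooth for $t>0$.

In the other terms substitute $u=|k|/y$. Their sum becomes
\[\int_0^\infty\kappa(u^2)w(u)\,du,\qquad w(u):=\sum_{k\neq0}\frac{e^{2\pi ik\beta}}{|k|}\big(1-\psi(|k|/u)\big).\]
To justify the interchange, cut the cusp at a height $Y\to\infty$. The partial sums of $\sum e^{2\pi ik\beta}/|k|$ are bounded and converge, because $\beta\notin\Z$, so dominated convergence applies. The function $w$ is a constant minus a locally finite sum. It is smooth on $[0,\infty)$ and constant near $0$. Finally,
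\[\int_0^\infty\kappa(u^2)w(u)\,du=\int_0^\infty\phi'(s)\int_0^{\pi/2}w(\sqrt s\sin\theta)\,d\theta\,ds.\]
The inner integral is smooth in $s$, so this too is the integral of $f$ against a smooth function.

\section{Potentials with trivial holonomy}\label{a:hol}

On closed surfaces, the next lemma follows from the Liv\v sic theorem and from \cite{GK}. We give a version of their argument which allows cusps.

\begin{lemma}\label{l:hol}
Let $(X,g)$ be as in the introduction. Let $b$ be a smooth real $1$-form such that $db$ has compact support and $\int_\gamma b\in2\pi\Z$ for every closed geodesic $\gamma$. Then $b\sim0$.
\end{lemma}

\begin{proof}
Write $db=f\,d\mathrm{vol}$. Let $G,H,V$ be the geodesic, horizontal and vertical vector fields on $SX$, so that $[V,G]=H$ and $[G,H]=KV$.

The flow is ergodic for the finite Liouville measure. Along a dense orbit, define $\sigma\in\R/2\pi\Z$ by $G\sigma=b(v)$. Suppose that two points of this orbit are $\epsilon$-close and lie in a fixed compact set. The segment between them is shadowed exponentially by a closed geodesic, and the annulus between the two curves has area $O(\epsilon)$. By Stokes' formula and the hypothesis, the two values of $\sigma$ differ by $O(\epsilon)$. So $\sigma$ extends to a locally Lipschitz map $SX\to\R/2\pi\Z$ with $G\sigma=b(v)$.

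Put $\xi:=V\sigma$ and $\eta:=H\sigma-b(v^\perp)$. These functions are locally bounded, and the commutation relations give
\begin{equation}\label{e:sys}
G\xi=-\eta,\qquad G\eta=K\xi-f
\end{equation}
in the sense of distributions. Let $Y_\rs,Y_\ru$ be the stable and unstable Jacobi fields with value $1$ at time $0$, and let $r_\rs,r_\ru$ be their logarithmic derivatives. By \eqref{e:sys} and the Riccati equation, $(\eta+r_\rs\xi)Y_\rs$ has derivative $-fY_\rs$ along almost every orbit, and similarly for $Y_\ru$. Recurrence to a compact set yields
\[\eta+r_\rs\xi=\int_0^\infty fY_\rs\,dt,\qquad\eta+r_\ru\xi=-\int_{-\infty}^0fY_\ru\,dt.\]
The functions $r_\rs,r_\ru$ are bounded and $r_\ru-r_\rs\geq c>0$. Hence $\xi$ and $\eta$ are bounded, and tend to $0$ in the cusps.

The integral of $\xi$ over a fibre is $2\pi$ times the degree of $\sigma$ on the fibres, which is constant. This degree vanishes. If there are cusps, this is because $\xi\to0$; if $X$ is closed, it is because the fibre is a torsion class in $H_1(SX)$. Since $f$ is constant on fibres, $\int_{SX}f\xi=0$. The bounded function $G(\xi\eta)$ has integral zero, so \eqref{e:sys} gives
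\[\int_{SX}(\eta^2-K\xi^2)=-\int_{SX}f\xi=0.\]
As $K<0$, we obtain $\xi=\eta=0$, and then $f=0$. So $b$ is closed. Its periods lie in $2\pi\Z$, because the classes of closed geodesics generate $H_1(X;\Z)$.
\end{proof}

\end{document}
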